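\documentclass[reqno,10pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}\newcommand{\cE}{\mathcal E}\newcommand{\cB}{\mathcal B}
\newcommand{\fg}{\mathfrak g}\newcommand{\fe}{\mathfrak e}
\newcommand{\pa}{\partial}\newcommand{\na}{\nabla}\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}\newcommand{\rl}{\rho^{\rm lin}}
\let\wh=\widehat\let\wt=\widetilde
\def\<{\langle}\def\>{\rangle}

\begin{document}
\title[Instability of Landau damped solutions]{Instability of Landau Damped Solutions below Gevrey 3:\\ Permanent Fields and Exponential Norm Growth}
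\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Landau damped solutions of the periodic Vlasov--Poisson system in dimension $d\ge2$ are unstable in every Gevrey class of exponent $s<1/3$. An arbitrarily small change of the initial datum gives a global positive solution whose field equals a nonzero steady wave after a finite time, and whose Lipschitz norm grows exponentially. The unperturbed solution may be a homogeneous equilibrium, a solution of the small-data Gevrey-3 theory, or an inhomogeneous solution of any size with a band-limited final state. Its limiting velocity distribution is assumed to be even. The proof uses two echo cascades in different directions. The first makes a one-dimensional marginal neutrally stable. The second removes from that marginal, exactly, the filaments left by the first.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
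\tableofcontents

\section{Introduction}
Let $\T=\R/2\pi\Z$. We study distributions $F(t,x,v)\ge0$ on $\T^d\times\R^d$, of mean density one, that solve
\begin{equation}\label{VP}
\pa_tF+v\cdot\na_xF+E\cdot\na_vF=0,\qquad E=\vs\na\Delta^{-1}(\rho-1),\qquad \rho=\int F\,dv .
\end{equation}
The sign $\vs=1$ describes a plasma and $\vs=-1$ a gravitating gas. The profile $f(t,z,v)=F(t,z+tv,v)$ solves
\begin{equation}\label{prof}
\pa_tf+E(t,z+tv)\cdot(\na_v-t\na_z)f=0 .
\end{equation}
Its limit as $t\to\infty$, when it exists, is called the final state.

\subsection{Damping, echoes, and steady waves}
Near an equilibrium that satisfies the Penrose condition \cite{Penrose}, the linearized field decays \cite{Landau}. Mouhot and Villani \cite{MV} proved the nonlinear statement for analytic data. The regularity was lowered to Gevrey exponents $s>1/3$ in \cite{BMM,GNR}, and to $s=1/3$ by Ionescu, Pausader, Wang and Widmayer \cite{IPWW}.

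At low regularity, Lin and Zeng \cite{LZ} found undamped BGK waves \cite{BGK} in every $H^\sigma$ neighborhood of an equilibrium for $\sigma<3/2$. They excluded such waves near stable equilibria for $\sigma>3/2$. At high regularity the obstacle is the plasma echo \cite{GOM}. Bedrossian \cite{Bed} built long nonlinear echo chains from Sobolev data, and Zillinger \cite{Zil} identified Gevrey 3 as the threshold of a linearized model. Related results for Couette flow and for weak collisions are \cite{DM,ZZ}. Luo \cite{Luo} superposed infinitely many cascades, just below Gevrey 3, and made the $H^{1000}$ norm of the profile diverge. In that solution the field still decays and the profile still converges.

We ask whether damping itself survives a small perturbation of a damped solution.

\subsection{Main result and its meaning}
With $d'=\lfloor d/2+1\rfloor$, set
\[
\|g\|_{s,\lambda_0}=\sum_{|\alpha|\le d'}\big\|e^{\lambda_0\<\na_{x,v}\>^s}(v^\alpha g)\big\|_{L^2}.
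\]
A function is \emph{band-limited} if its Fourier transform has compact support. A band-limited profile creates no field at large times, so it is then a constant solution of \eqref{prof}. We call a smooth solution on $[0,\infty)$ \emph{free} if its profile is eventually equal to a band-limited function.

\begin{thm}[Instability of damped solutions]\label{T}
Let $d\ge2$, $\vs=\pm1$, $0<s<1/3$ and $\lambda_0,\eps>0$. Let $F^0\ge0$ be a free solution of \eqref{VP} in the Schwartz class, of any size, such that the spatial average of its final state is even in $v$. Then \eqref{VP} has a global smooth solution $F>0$ with
\[
\|F(0)-F^0(0)\|_{s,\lambda_0}\le\eps
\]
and the following properties. There are $t_*,c,\omega>0$, a vector $\mathbf p\in\Z^d\setminus\{0\}$ and a nonconstant function $\phi$ on $\T$ such that, for all $t\ge t_*$,
\begin{equation}\label{concl}
E(t,x)=-\na_x\big[\phi(\mathbf p\cdot x)\big],\qquad \|\na_{x,v}F(t)\|_{L^\infty}\ge ce^{\omega t}.
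\end{equation}
\end{thm}

\begin{cor}\label{C}
The conclusion of Theorem \ref{T} also holds in the following cases.
\begin{enumerate}[(a)]
\item $F^0=\mu(v)\ge0$ is an even equilibrium with $\|\mu\|_{1/3,\lambda_1}<\infty$ for some $\lambda_1>0$, for example the Maxwellian.
\item $\vs=1$, $\mu$ is as in (a) and satisfies the regularity and Penrose hypotheses of \cite{IPWW}, and $F^0\ge0$ is any solution with $\|F^0(0)-\mu\|_{1/3,\lambda_1}$ sufficiently small whose final state has an even spatial average.
\end{enumerate}
\end{cor}

\begin{rmk}
The evenness in (b) is automatic if $F^0(0,-x,-v)=F^0(0,x,v)$. By \cite{IPWW}, each solution in (b) keeps damping under small Gevrey-3 perturbations. So $1/3$ is the exact stability exponent for the decay of the field at each of these solutions.
\end{rmk}

\begin{rmk}
By Sobolev embedding, the $H^\sigma$ norms of $F$ and of its profile grow exponentially for every $\sigma>d+1$.
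\end{rmk}

\begin{rmk}[Limitations]
The case $d=1$ is not settled here, because the proof needs a second direction. The construction of \cite{Luo} is one-dimensional and works in a space closer to Gevrey 3 than ours. Our wave $\phi$ is very small and we give no lower bound for it. Our data have polynomial velocity tails.
\end{rmk}

\subsection{The echo balance and new ingredients}
Consider a background wave of amplitude $a$ and spatial frequency $N$, which we call the pump. It moves a packet with velocity frequency $T$ from mode $k$ to mode $k-N$, and multiplies its size by about $aNT/k^3$. A chain of $T^{s_1}$ steps, with $s<s_1<1/3$, therefore beats the Gevrey cost $e^{T^s}$. This mechanism, and the comparison of the leading chain with the chains of its harmonics, are taken from \cite{Bed,Zil,Luo}. Band-limited backgrounds were used in \cite{Zil}, and analytic norms with a shrinking radius in \cite{MV,GNR}. The bifurcation from a neutrally stable profile follows \cite{LZ}. We add three ingredients.
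\begin{enumerate}[(i)]
\item The pump has frequency $N\approx\log T$. The last echo can then displace particles by a distance of order one without starting larger echoes.
\item The profile is measured in a weight that grows with the profile frequency and decays with the physical velocity frequency. This replaces the Taylor hierarchy of \cite{Luo} by a single estimate.
\item An oblique cascade makes the phase of a marginal equidistributed. Together with a linear correction, this makes the marginal exactly homogeneous.
\end{enumerate}

\subsection{Strategy of the proof}
The proof has three steps. Each changes the initial datum by an arbitrarily small amount.

\smallskip\noindent\emph{Step 1: a neutral mode.} A cascade in the first direction ends at spatial mode zero. It leaves a small velocity ripple with a large derivative, which we tune so that the first marginal is neutrally stable. That marginal also contains the pump and other filaments.

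\smallskip\noindent\emph{Step 2: removal of the filaments.} A much later cascade in a second direction averages these filaments out of the first marginal. After each cascade we switch the field off in finite time, so the two cascades do not interact.

\smallskip\noindent\emph{Step 3: the steady wave.} We replace the homogeneous marginal by a nearby BGK wave. The rest of the distribution carries no charge from then on.

\subsection{Notation and conventions}
We use $\wh f(k,\xi)=(2\pi)^{-d}\iint fe^{-ik\cdot z-i\xi\cdot v}dz\,dv$, so that $\rho_k(t)=\wh f(t,k,kt)$.

Fix $m=d+4$. Let $\nu_1$ be an even band-limited probability density on $\R$ comparable to $\<v\>^{-m}$; one is obtained by convolving $\<v\>^{-m}$ with a nonnegative band-limited Schwartz function. Put $\nu(v)=\prod_i\nu_1(v_i)$ and
\[
[g]_{s,r}=\sup_\alpha\ r^{|\alpha|}(|\alpha|!)^{-1/s}\|\nu^{-1}\pa^\alpha g\|_{L^\infty}.
\]
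We write $g_n\to g$ in $\cG^s$ if $[g_n-g]_{s,r}\to0$ for some $r>0$. This implies convergence in $\|\cdot\|_{s',\lambda_0}$ for all $s'<s$ and all $\lambda_0$. After increasing $s$ slightly, it therefore suffices to work in $\cG^s$. Convergence in $\cG^1$ means weighted uniform convergence on a complex strip. Bernstein's inequality gives
\begin{equation}\label{bern}
|g|\le\eps\nu,\quad \operatorname{supp}\wh g\subset\{|k|+|\xi|\le R\},\quad R\ge1\quad\Longrightarrow\quad [g]_{s,1}\le C\eps e^{CR^s}.
\end{equation}

For functions on $\R$, let $\|\beta\|_A=(2\pi)^{-1}\|\wh\beta\|_{L^1}$. Let $\cB$ be the class of real compactly supported $\beta$ with $\wh\beta(\zeta)=O(e^{-c|\zeta|^{4/5}})$ for some $c>0$. For a profile on $\T\times\R$ define
\[
L(g)=\tfrac12\int|\xi|\,\wh g(0,\xi)\,d\xi .
\]
If $g=g(v)$ is even, then $L(g)=-\int g'(v)v^{-1}dv$.

\subsection{The single cascade}
Both cascades come from the following one-dimensional statement. The parameter $\fe$ is the mode at which the chain ends.

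\begin{prop}\label{P}
For $0<s<1/3$ there is $b=b(s)>0$ with the following property. Let $\mu(v)$ be real and band-limited, with $|\mu|\le C\nu_1$, $\int\mu=1$ and $\int|\zeta\wh\mu(\zeta)|d\zeta\le\frac1{20}$. Let $\beta\in\cB$ with $\|\beta\|_A\le b$, and let $\fe\in\{0,1\}$. For large $T$ there are real band-limited Schwartz functions $g_T$ on $\T\times\R$, with zero spatial average and $g_T\to0$ in $\cG^s$ as $T\to\infty$, such that the solution with profile $f(1)=\mu+g_T$ satisfies:
\begin{enumerate}[(i)]
\item $f(t)=f(1)$ for $1\le t\le T^{2/3}$, and
\[
\sum_{k\ne0}\int_1^\infty e^{|k|t/T}|\rho_k|\,dt<\infty,\qquad \sup_{t\ge1}\int|\zeta||\wh f(t,0,\zeta)|\,d\zeta\le\tfrac14 .
\]
\item If $\fe=0$, then $L(f(\infty))=L(\mu)+\vs\beta(0)/2+o(1)$. If $\mu$ and $\beta$ are even, then $f(t,-z,-v)=f(t,z,v)$. All of this holds uniformly for the family $\tau\beta$, $|\tau|\le1$, and $L(f(\infty))$ is continuous in $\tau$.
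\item If $\fe=1$, the total displacement along the characteristic of \eqref{prof} starting at $(z,v)$ satisfies, uniformly,
\[
\Delta z=-\beta(v)\sin(z+Tv)+o(1),\qquad T\Delta v=\beta(v)\sin(z+Tv)+o(1).
\]
\end{enumerate}
\end{prop}

\subsection{Organization of the paper}
Section 2 constructs the linear chain and Section 3 proves the weighted estimates. Section 4 completes the proof of Proposition \ref{P}. Section 5 embeds a cascade in higher dimension and switches it off. Section 6 proves Theorem \ref{T} and Corollary \ref{C}. Stability on bounded time intervals is proved in the appendix.

\section{The linear echo chain}
In Sections 2--4 the phase space is $\T\times\R$, and $C$ depends only on $s$. The constants $C',c$ and the lower bound on $T$ may also depend on $\mu$ and $\beta$. Fix $s<s_1<1/3$ and $\theta=(1-3s_1)/2$, and set
\[
a=T^{-\theta},\quad N=\lceil\log T\rceil,\quad J=\lfloor T^{s_1}\rfloor,\quad W=T^{1/2},\quad k_n=\fe+nN,\quad t_0=\frac{T-W}{k_J},
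\]
\[
\Gamma(t)=aNt^3/T^2,\qquad \Gamma_n=\Gamma(T/k_n)=aNT/k_n^3 .
\]
For large $T$ we have $t_0\ge T^{2/3}$ and $\Gamma(t_0)\ge T^{2\theta/3}$.

\subsection{Fourier--Volterra formulation}
Equation \eqref{prof} reads
\begin{equation}\label{F}
\pa_t\wh f(l,\zeta)=-\vs\sum_{j\ne0}\frac{\rho_j(t)}j(\zeta-lt)\wh f(l-j,\zeta-jt).
\end{equation}
Hence $\rho_k(t)=\wh f(t_0,k,kt)+\cE(\rho,f)_k(t)$, where
\begin{equation}\label{echo}
\cE(\rho,g)_k(t)=-\vs\sum_{j\ne0}\int_{t_0}^t\frac{\rho_j(\tau)}j\,k(t-\tau)\,\wh g(\tau,k-j,kt-j\tau)\,d\tau .
\end{equation}
We take $g_T=p+h$. The pump $p$ has modes $\pm N$, with $\wh p(\pm N,\zeta)=a\wh\varphi(\zeta)$. Here $\wh\varphi\ge0$ is smooth, even, supported in $[-1,1]$, of integral one, and independent of $T$. The pump has no density for $t\ge1$. By \eqref{bern}, $p\to0$ in $\cG^s$, since $ae^{CN^s}\to0$.

\subsection{Construction of the seed}
\begin{lem}\label{Llin}
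For a suitable $\varphi$ there are a real Schwartz function $h$ with spectrum in $\pm(\{k_J\}\times[T-W,T+W])$, and a real density $\rl$ with the following properties. It is carried by the nonzero modes $\pm k_n$, $0\le n\le J$, and by the times $||k|t-T|\le W$. Moreover:
\begin{enumerate}[(a)]
\item $k_n\int|\rl_{k_n}|dt\le CbT^{-1}(1.06)^n/(\Gamma_1\cdots\Gamma_n)$. The bound with $n=J$ holds for $\int|\wh h(k_J,\xi)|d\xi$, and $h\to0$ in $\cG^s$.
\item The error $\mathcal R_k=\rl_k-\wh h(k,kt)-\cE(\rl,\mu+p)_k$ is supported in $\{t\ge t_0,\ |k|t\le2T\}$, and $\sum_k|k|\int|\mathcal R_k|dt\le e^{-cT^{3/8}}$.
\item If $\fe=1$, then $T\int\rl_1e^{itv}dt=\frac\vs2\beta(v)e^{iTv}+o(1)$ uniformly in $v$. If $\fe=0$, the function $r(\xi)=-\vs aN^{-1}\xi\int\rl_N(\tau)\wh\varphi(\xi-N\tau)d\tau$ satisfies $\int|\xi|r\,d\xi\to\vs\beta(0)/2$.
\end{enumerate}
The seed $h$ is linear in $\tau$ along the family $\tau\beta$, and $\wh h$ is real if $\mu$ and $\beta$ are even.
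\end{lem}

\begin{proof}
\emph{Step 1: a local recurrence.} In $\cE(\rho,p)_k$ with $k>0$, the condition $t>\tau$ selects $j=k+N$ and is then automatic. With $r_n(\xi)=\rho_{k_n}(\xi/k_n)$, the linear equation at mode $k_{n-1}$ is
\begin{equation}\label{rec}
r_{n-1}+\frac{\vs}{k_{n-1}^2}(\zeta_+\wh\mu)*r_{n-1}
=-\frac{\vs a}{k_n^2}\Big[(\zeta\wh\varphi)*r_n+\frac N{k_n}\wh\varphi*(\xi r_n)\Big].
\end{equation}
At mode $k_J$ the right side is $\wh h(k_J,\cdot)$. If $k_0=0$ we omit the second term on the left for $n=1$; then $r_0$ has the form of the function $r$ in (c).

Write $r_n(\xi)=\int e^{-iu(\xi-T)}\psi_n(u)du$ and
\[
\Phi(u)=\int\wh\varphi(\zeta)e^{iu\zeta}d\zeta,\qquad D_n(u)=1+\vs k_n^{-2}\int_0^\infty\zeta\wh\mu(\zeta)e^{iu\zeta}d\zeta ,
\]
with $D_0=1$ if $k_0=0$. Then \eqref{rec} becomes
\[
D_{n-1}\psi_{n-1}=-\vs\Gamma_n\Big[\Phi\Big(1-\frac iT\pa_u\Big)-\frac{ik_n}{NT}\Phi'\Big]\psi_n .
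\]
Substitute
\[
\psi_n=\frac{\vs}{4\pi T}\prod_{j=1}^n(-\vs\Gamma_j)^{-1}\ \Phi^{-n}\prod_{j<n}D_j\ y_n .
\]
The recurrence reduces to
\begin{equation}\label{y}
y_{n-1}=y_n-\frac iT(y_n'+A_ny_n),\qquad A_n=\frac\fe N\frac{\Phi'}\Phi+\sum_{j<n}\frac{D_j'}{D_j}.
\end{equation}
We take $y_J=\beta$. Every $y_n$ is then supported in $\operatorname{supp}\beta$.

\emph{Step 2: bounds.} For $y=\int e^{iu\zeta}dm(\zeta)$, let $|y|_\varpi=\int e^{\varpi|\zeta|^{3/4}}|dm|$. This is a Banach algebra norm, and $|\beta|_0\le b$. Choose $\varpi>0$ so small that $|D_n-1|_\varpi\le1/(10k_n^2)$ whenever $k_n\ne0$.

Take $\chi\in\cB$ equal to one near $\operatorname{supp}\beta$. If $\wh\varphi$ is sufficiently concentrated at zero, then $|\chi(1-\Phi)|_\varpi\le1/20$. Near $\operatorname{supp}\beta$ we may replace $\Phi^{-1}$ by $(1-\chi(1-\Phi))^{-1}$, whose norm is less than $1.06$. In particular $|A_n|_\varpi\le C'$.

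Since $1+|\zeta|/T\le\exp(C|\zeta/T|^{3/4})$, each step of \eqref{y} costs $CT^{-3/4}$ in $\varpi$ and a factor $1+C'/T$ in norm. As $JT^{-3/4}\to0$, we obtain
\[
|y_n|_{\varpi/2}\le C',\qquad |y_n-\beta|_0\le C'J/T\qquad(0\le n\le J).
\]
Because $\|r_n\|_{L^1}=2\pi|\psi_n|_0$, the functions $r_n$ satisfy the bound in (a). They also satisfy (c), since $\psi_0=\vs y_0/(4\pi T)$.

\emph{Step 3: truncation.} Multiply the $r_n$ and the seed by a smooth cutoff that equals one for $|\xi-T|\le W/2$ and vanishes for $|\xi-T|\ge W$. The removed tails are $O(e^{-cW^{3/4}})$ in $L^1$ with any polynomial weight. This proves (b) and preserves (a) and (c).

The mode $k_J$ of $h$ is the convolution of $2\pi e^{iTv}D_J\psi_J$ with a modulated Schwartz approximate identity. Thus $|h|\le C'e^{-J}\nu_1$, and \eqref{bern} gives $[h]_{s,1}\le C'e^{CT^s-J}\to0$. Finally, for even $\mu$ and $\beta$ the recurrence preserves the symmetry $\psi_n(-u)=\overline{\psi_n(u)}$, so $\wh h$ is real.
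\end{proof}

\section{Weighted estimates}
\subsection{Weights for the density}
For $t\ge t_0$ define
\[
\sigma_0(t)=\frac1N\log\Big(\frac34\Gamma(t)\Big),\quad \gamma(t)=8\min\Big\{\Big(\frac tT\Big)^{3/2},\Big(\frac tT\Big)^{1/2}\Big\},\quad
\lambda(t)=\frac1T+\int_t^\infty\frac{\sigma_0+\gamma}{\tau^2}d\tau .
\]
The functions $\sigma_0$ and $\gamma$ increase, and $\theta/2\le\sigma_0\le1+3N^{-1}\log^+(t/T)$. Therefore
\begin{equation}\label{lam}
\frac1T+\frac{\sigma_0(t)+\gamma(t)}t\le\lambda(t)\le C\Big(\frac1T+\frac1t\Big).
\end{equation}
Let $\omega_i(\xi)=\max(|\xi|,iT)$, $M(t)=\max(1,t/T)^2$ and $\Lambda=\max(1,T/|jt|)$. We use two norms:
\[
\|\rho\|_1=\sum_{j\ne0}|j|\int_{t_0}^\infty|\rho_j|e^{\lambda\omega_1(jt)}M\Lambda^2dt,\qquad
\|\rho\|_2=\sum_{j\ne0}|j|\int_{t_0}^\infty|\rho_j|e^{\lambda\omega_2(jt)}M\,dt .
\]
The factor $\Lambda$ enters through the inequality
\begin{equation}\label{j}
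|j|^{-1}\le\min(1,t/T)\Lambda .
\end{equation}

\begin{lem}\label{Lnorm}
We have $\|\rho\|_1\le C\|\rho\|_2$, $\|\rl\|_1\le Cb/T$ and $\|\mathcal R\|_2\le T^{-2}$.
\end{lem}
\begin{proof}
If $\Lambda>1$, then $\Lambda\le T/t$ and $\lambda(\omega_2-\omega_1)=\lambda T\ge\theta T/(2t)$. This gives the first bound. Next,
\[
T\lambda(T/k_n)\le C+\int_0^{k_n}\sigma_0(T/k)dk\le C+\sum_{i=1}^n\Big(\log\frac{3\Gamma_i}4+\frac3i\Big),
\]
where we used $-\int_0^1\log(1-x/i)dx\le1/i$. On the support of $\rl_{k_n}$, the exponent $\lambda\omega_1$ differs from the left side by $O(k_JW/T)=o(1)$. By Lemma \ref{Llin}(a), the mode $k_n$ contributes at most $CbT^{-1}(1+n)^3(0.8)^n$, which is summable. On the support of $\mathcal R$ the weight is at most $e^{Ck_J}$, and $k_J\ll T^{3/8}$.
\end{proof}

\subsection{Weights for the profile}
Put $x=x(t,l,\zeta)=|\zeta/t-l|$ and $\|g\|_\Omega=\sum_l\int\Omega|\wh g|d\zeta$. Let $g$ solve \eqref{F} with a prescribed real density $\rho$ and a source $S$. Suppose that
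\begin{equation}\label{hyp}
\Omega(t,l+j,\zeta+jt)\le\Omega_j(t)\Omega(t,l,\zeta),\qquad \pa_t\log\Omega\le-xt\sum_j|\rho_j/j|\Omega_j .
\end{equation}
Then
\begin{equation}\label{tr}
\|g(t)\|_\Omega\le\|g(t_0)\|_\Omega+\int_{t_0}^t\|S\|_\Omega\,d\tau .
\end{equation}
Indeed, the factor $|\zeta-lt|=tx$ in \eqref{F} is unchanged by the shift $(j,jt)$, so the decrease of $\Omega$ absorbs the transport term. To justify the computation, truncate \eqref{F} to a ball in $(l,\zeta)$. The truncated operator is skew-adjoint, the truncated solutions converge weakly in $L^2$, and $\|\cdot\|_\Omega$ is lower semicontinuous. The same estimate holds backward in time if $\pa_t$ is replaced by $-\pa_t$ in \eqref{hyp}.

The frequencies of the chain lie near a lattice. To record this, set
\[
q(l,\zeta)=\min\{1,\operatorname{dist}(\fe\zeta/T-l,N\Z)\}.
\]
This function is subadditive, and $q(j,jt)\le W/T$ on the support of $\rl$. Given $\rho$, define
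\[
\Omega_j(t)=\Big(1+\frac{|j|t}T\Big)\big(1+Nq(j,jt)\big)e^{\lambda|j|t},\qquad \sigma_1(t)=\int_{t_0}^t\tau\sum_j\Big|\frac{\rho_j}j\Big|\Omega_j\,d\tau,
\]
\[
\Omega(t,l,\zeta)=\Big(1+\frac{|\zeta|}T\Big)\big(1+Nq(l,\zeta)\big)\exp\big(\lambda\omega_1(\zeta)-(\sigma_0+\sigma_1)x\big).
\]

\begin{lem}\label{Lprof}
Let $b$ be small, and let $\rho=\rl+\varrho$ be real with $\|\varrho\|_2\le b/(NT)$. Let $f$ solve \eqref{F} with this prescribed density and $f(t_0)=\mu+p+h$. Then $\sigma_1\le\gamma/4$, and $\wt f=f-\mu-p$ satisfies $\sup_t\|\wt f(t)\|_\Omega\le Cb/T$.
\end{lem}
\begin{proof}
Let $\|\rho\|_*$ be the norm $\|\rho\|_1$ with the extra factor $1+Nq(j,jt)$. Lemma \ref{Lnorm} gives $\|\rho\|_*\le Cb/T$. By \eqref{j},
\[
\tau j^{-2}(1+|j|\tau/T)\le2T\min(1,\tau/T)^3M\Lambda^2 .
\]
Hence $\sigma_1(t)\le Cb\min(1,t/T)^3\le\gamma(t)/4$.

The first condition in \eqref{hyp} is clear. For the second, use $|\pa_tx|\le|\zeta|/t^2$ and $\sigma_0'\ge0$:
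\[
\pa_t\log\Omega\le\big(\lambda'+(\sigma_0+\sigma_1)t^{-2}\big)|\zeta|-\sigma_1'x\le-\sigma_1'x .
\]

The function $\wt f$ has datum $h$, and $\|h\|_{\Omega(t_0)}\le Cb/T$ as in Lemma \ref{Lnorm}. Its source is the action of $\rho$ on $\mu+p$. The term with $\mu$ contributes at most $C\|\rho\|_*$ to \eqref{tr}, since $\wh\mu$ has fixed compact support and $\lambda=o(1)$.

In the term with $p$ we have $|x-N|\le1/\tau$, so $e^{-\sigma_0x}\le C/\Gamma(\tau)$. Apart from the factors $e^{\lambda\omega_1}$ and $1+Nq$, its size relative to $|j||\rho_j|$ is at most
\[
C\frac{aN\tau}{j^2\Gamma(\tau)}\Big(1+\frac{|j|\tau}T\Big)=C\Big(\frac T{j\tau}\Big)^2\Big(1+\frac{|j|\tau}T\Big)\le C\Lambda^2 .
\]
So this term also contributes at most $C\|\rho\|_*$.
\end{proof}

\subsection{Estimates for the echo operator}
\begin{lem}\label{Lecho}
For every density $\varrho$, we have $\|\cE(\varrho,\mu+p)\|_2\le\frac12\|\varrho\|_2$. If $\sigma_1\le\gamma/4$ and $\sup_t\|g\|_\Omega\le Y$, then
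\[
\|\cE(\varrho,g)\|_2\le CTY\|\varrho\|_2,\qquad \|\cE(\rl,g)\|_2\le CbY/N .
\]
\end{lem}
\begin{proof}
In \eqref{echo} write $\xi=kt$, $l=k-j$, $\zeta=\xi-j\tau$ and $x=x(\tau,l,\zeta)$. Then $k(t-\tau)=\zeta-l\tau$. For fixed $(j,\tau,l)$ we have $|k|dt=d\zeta$.

We have $|\xi|\int_\tau^tr^{-2}dr=x$. Since $\gamma\ge8$ beyond time $T$, we also have $\frac12|\xi|\int_\tau^t\gamma r^{-2}dr\ge\log(M(t)/M(\tau))$. With $\kappa=\omega_2(\xi)/|\xi|\ge1$, this yields
\begin{equation}\label{drop}
e^{\lambda(t)\omega_2(\xi)}M(t)\le e^{\lambda(\tau)\omega_2(\xi)}M(\tau)\,e^{-\kappa\sigma_0(\tau)x-\gamma(\tau)x/2}.
\end{equation}

\emph{The equilibrium.} By \eqref{drop}, the norm of $\cE(\cdot,\mu)$ is at most $(1+o(1))/20$.

\emph{The pump.} Here $|\zeta|\le1$, and $t>\tau$ selects one of the two values $l=\pm N$. Also $\kappa\sigma_0/\tau\le CT/t_0^2\to0$ and $T/|\xi|\le\kappa/2$. The operator norm is therefore at most the supremum of
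\[
(1+o(1))\frac{aN\tau}{j^2}\Big(\frac34\Gamma(\tau)\Big)^{-\kappa}\le(1+o(1))\frac{\kappa^2}3\Big(\frac34\Gamma(\tau)\Big)^{1-\kappa}\le\frac25 .
\]

\emph{The remaining profile.} Use \eqref{drop} and $\omega_2(\xi)\le\omega_1(j\tau)+\omega_1(\zeta)$. This gives $\|\cE(\rho,g)\|_2\le Y\|\rho\|_1\sup K$, where
\[
K=\frac{\tau xe^{-\gamma(\tau)x/4}}{j^2\Lambda^2(1+|\zeta|/T)(1+Nq(l,\zeta))}
\]
and $(j,\tau)$ ranges over the support of $\rho$.

For $\tau\le T$, \eqref{j} gives $K\le CT(\tau/T)^{3/2}$. For $\tau\ge T$ there are two cases. If $\tau x\le2|\zeta|$, then $K\le2T$. Otherwise $l\ne0$ and $x\ge2/3$, so $K\le C\tau e^{-\gamma/12}\le CT$. This proves the bound for $\cE(\varrho,g)$.

On the support of $\rl$, either $\tau\le2T/N$, and then $K\le CTN^{-3/2}$, or $\fe=1$ and $|\tau-T|\le W$. In the second case $\gamma\ge4$. Comparing $x$ with $|\zeta/T-l|$, we find
\[
xe^{-x}\le q(l,\zeta)+Ne^{-N/2}+2|\zeta|W/T^2 .
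\]
Thus $K\le CT/N$ in both cases.
\end{proof}

\section{Nonlinear closure of the cascade}
\begin{proof}[Proof of Proposition \ref{P}]
\emph{Step 1: the global bound.} The profile $\mu+p+h$ creates no field on $[1,t_0]$. For $t\ge t_0$ we use the usual iteration: transport this profile by the field of a given density, and take the density of the result. Start from $\rl$. If the given density is $\rl+\varrho$, the new one is $\rl+\varrho'$ with
\[
\varrho'=\cE(\varrho,\mu+p)+\cE(\rl+\varrho,\wt f)-\mathcal R .
\]
If $\|\varrho\|_2\le b/(NT)$, Lemmas \ref{Lnorm}--\ref{Lecho} give
\[
\|\varrho'\|_2\le\Big(\frac12+Cb\Big)\frac b{NT}+T^{-2}\le\frac b{NT}
\]
for small $b$ and large $T$. This fixes $b$.

On a bounded time interval the flows of the iterates are uniformly smooth. The difference of two successive densities is then bounded by the time integral of the previous difference, so the iterates converge to the classical solution. By Fatou's lemma, its density satisfies $\|\varrho\|_2\le b/(NT)$, and Lemma \ref{Lprof} applies to it.

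Statement (i) follows. Indeed $\lambda\ge1/T$, and \eqref{lam} gives $\Omega(t,0,\zeta)\ge|\zeta|/T$, so that $\int|\zeta||\wh f(t,0,\zeta)|d\zeta\le\frac1{20}+Cb$.

\emph{Step 2: the output for $\fe=0$.} Integrate \eqref{F} at $l=0$:
\[
\wh f(\infty,0,\xi)-\wh\mu(\xi)=-\vs\sum_j\int_{t_0}^\infty\frac{\rho_j}j\,\xi\,\big(\wh p+\wh{\wt f}\,\big)(\tau,-j,\xi-j\tau)\,d\tau .
\]
By Lemma \ref{Llin}(c), the product of $\rl$ and $p$ contributes $\vs\beta(0)/2+o(1)$ to $L$.

In the product of $\varrho$ and $p$ we have $|j|=N$. Then $e^{\lambda\omega_1(j\tau)}\ge\frac34\Gamma(\tau)$ and $a\tau^2/\Gamma(\tau)\le T\Lambda$. This product contributes at most $CT\|\varrho\|_1=o(1)$.

In the terms with $\wt f$ we have $x=|\xi|/\tau$, so $e^{\lambda\omega_1(j\tau)}\Omega\ge e^{|\xi|/T}$ by \eqref{lam}. By \eqref{j}, these terms contribute at most
\[
CT^2\,\frac bT\,\big(N^{-2}\|\rl\|_1+\|\varrho\|_1\big)=o(1).
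\]
The last two estimates do not use the factor $M$, so the time integral converges uniformly for the family $\tau\beta$. Lemma \ref{Lfin} then gives continuity in the parameter. The symmetry follows from Lemma \ref{Llin} and uniqueness.

\emph{Step 3: the output for $\fe=1$.} Let $E^*$ be the field of $\rl_{\pm1}$. By \eqref{j},
\[
\int(T+t)\|E-E^*\|_\infty dt\le CT\big(N^{-2}\|\rl\|_1+\|\varrho\|_1\big)=o(1).
\]
The field $E^*$ is supported in $|t-T|\le W$, and $\int\|E^*\|_{C^1}dt\le C/T$. During this interval, the particle starting from $(z,v)$ is therefore at the physical position $z+tv+o(1)$. Lemma \ref{Llin}(c) gives
\[
T\Delta v=T\int E^*(t,z+tv)dt+o(1)=\beta(v)\sin(z+Tv)+o(1).
\]
Since $\dot z=-t\dot v$, we also have $\Delta z=-T\Delta v+o(1)$.
\end{proof}

\section{Switching off a cascade}
\subsection{Marginals}
Let $A\in SL_d(\Z)$ and $\fg=AA^T$. In the variables $(Ax,Av)$, the system keeps the form \eqref{VP}, with $E=\vs\fg\na(\na\cdot\fg\na)^{-1}(\rho-1)$. From now on we work in such variables. The matrix $A$ is chosen in Section 6.

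For $i\in\{1,2\}$ and an integer $Q\ge1$, define the marginal $\Pi_i^Qf$ on $\T\times\R$, and a right inverse of it, by
\[
\wh{\Pi_i^Qf}(k,\xi)=\wh f(kQe_i,\xi Qe_i),\qquad \iota_i^Qg=Qg(Qz_i,Qv_i)\prod_{j\ne i}\vartheta(v_j).
\]
Here $\vartheta$ is a fixed even band-limited Schwartz function of integral one. We omit $Q$ when $Q=1$.

Call $f$ \emph{$(i,Q)$-admissible with band $B$} if two conditions hold: $\wh f$ is supported in $\{|\xi_j|\le B\text{ for all }j\ne i\}$, and $\wh f(ne_i,\cdot)=0$ for $n\notin Q\Z$. For $t>B$ the density of such a profile is the density of its marginal, evaluated at $Qx_i$.

Let the marginal evolve by the one-dimensional system in the variables $(y,u)=(Qz_i,Qv_i)$, with displacements $(\Delta y,\Delta u)$. The corresponding flow in dimension $d$ is
\begin{equation}\label{lift}
(z,v)\mapsto\Big(z+\frac{\Delta y}Q\mathbf w,\ v+\frac{\Delta u}Q\mathbf w\Big),\qquad \mathbf w=\frac{\fg e_i}{\fg_{ii}} .
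\end{equation}
It commutes with translations in $(z_j,v_j)$ for $j\ne i$, and with the translation of $z_i$ by $2\pi/Q$. It therefore conserves the frequencies $(k_j,\xi_j)_{j\ne i}$ and the class of $k_i$ modulo $Q$. In particular it preserves admissibility. Hence, for $t>B$, transporting an admissible profile by \eqref{lift} gives an exact solution.

\subsection{Approximation by free solutions}
The next proposition is a stability statement for the final-state problem, in the spirit of \cite{CM,IPWW}. Write $\|g\|_{(\delta)}=\sum_l\int e^{\delta(|l|+|\zeta|)}|\wh g|d\zeta$.

\begin{prop}\label{Pcut}
Let $\mathbf f$ be the profile of a solution on $[0,\infty)$ with $\nu^{-1}(|\mathbf f|+|\na\mathbf f|)$ bounded on bounded time intervals. Suppose that, at some time $t_1>B\ge1$, it is band-limited and $(i,Q)$-admissible with band $B$. Suppose also that $f=\Pi_i^Q\mathbf f$ satisfies the two bounds of Proposition \ref{P}(i) for $t\ge t_1$. Then $\mathbf f(t)$ converges in $\cG^1$ to a final state $G$.

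Let $G_n\to G$ in $\cG^1$ be real, of mean density one, admissible with band $B$, and with spectrum in $\{|k|+|\xi|\le n\}$. Assume that $\|\Pi_i^Q(G_n-G)\|_{(\delta)}\le Ce^{-\delta n}$ for some $\delta>0$. Then, for large $n$, there is a free solution with final state $G_n$. Its initial datum converges to $\mathbf f(0)$ in $\cG^s$.
\end{prop}

The hypotheses hold for $G_n=\chi(D/n)G$, where $\chi$ is an even smooth cutoff supported in $\{|k|+|\xi|\le1\}$ and equal to one near zero.

\begin{proof}
In this proof, constants may depend on the fixed solution.

\emph{Step 1: analyticity.} The vector field $E(t,z+tv)(-t,1)$ of the marginal is holomorphic in $(z,v)$ on a fixed strip, where its size is integrable against $e^{ct}$. Its flow and the inverse flow are therefore holomorphic on a smaller strip, have bounded displacement, and converge exponentially. This gives the final state. For small $\delta,c>0$ and $t_n=n+1$, it also gives
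\[
\sup_t\|f(t)\|_{(4\delta)}\le C,\qquad \sum_{j\ne0}|\rho_j(t)|e^{4\delta|j|(1+t)}\le C,\qquad \|\Pi_i^QG_n-f(t_n)\|_{(2\delta)}\le Ce^{-4ct_n}.
\]
After decreasing $\delta$, we also have $\int|\zeta||\wh f(t,0,\zeta)|e^{2\delta|\zeta|}d\zeta\le1/3$ for all $t\ge t_1$.

\emph{Step 2: the backward profile estimate.} We solve the one-dimensional system on $[\bar t,t_n]$ with terminal value $\Pi_i^QG_n$. Here $\bar t$ is large and independent of $n$. We use the iteration of Section 4, starting from $\rho$. Set
\[
\lambda(t)=\delta(2-1/t),\qquad \Omega_j=e^{\delta|j|+\lambda|j|t},\qquad \|\varrho\|=\sum_j|j|\int_{\bar t}^{t_n}|\varrho_j|\Omega_je^{ct}dt .
\]
Suppose that $\|\varrho\|\le\eps_n:=e^{-2ct_n}$. Let $f+g$ be transported by the field of $\rho+\varrho$, and put
\[
\sigma(t)=\int_t^{t_n}\tau\sum_j|\rho_j+\varrho_j|\Omega_jd\tau\le\frac\delta2,\qquad \Omega=e^{\delta|l|+\lambda|\zeta|-\sigma x}.
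\]
The backward form of \eqref{hyp} holds, since $\lambda'\ge\sigma/t^2$. The source of $g$ is the action of $\varrho$ on $f$. Hence \eqref{tr} gives $\|g(t)\|_\Omega\le Cte^{-ct}\eps_n$.

\emph{Step 3: the backward density estimate.} The new density difference has three parts. The terminal value contributes at most $Ce^{-3ct_n}$. The other two parts are the backward versions of $\cE(\rho+\varrho,g)$ and $\cE(\varrho,f)$. We keep the notation of Lemma \ref{Lecho}, now with $\tau>t$.

Since $(\lambda(\tau)-\lambda(t))|\xi|=\delta x$, we have $\tau x\,\Omega_k(t)\le C\tau\,\Omega_j(\tau)\Omega(\tau,l,\zeta)$. So the part with $g$ is at most
\[
C\eps_n\int_{\bar t}^{t_n}\tau^2\sum_j|\rho_j+\varrho_j|\Omega_jd\tau\le C\eps_n(e^{-\delta\bar t}+t_n^2\eps_n).
\]

In the part with $f$, the mode $l=0$ contributes at most $\eps_n/3$. For $l\ne0$ we use $|k|\le|j|(1+|l|)$. The contribution is at most $C\eps_n$ times the supremum of
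\[
(1+|l|)\,|j|^{-1}(\tau-t)\,e^{-c(\tau-t)-2\delta(|l|+|\zeta|)} .
\]
This expression is small unless $j$, $l$, $\zeta$ and $\tau-t$ are all bounded. In that case the identity $|\zeta-l\tau|=|k|(\tau-t)$ bounds $\tau$. So the supremum tends to zero as $\bar t\to\infty$.

For large $\bar t$ and $n$, the ball $\|\varrho\|\le\eps_n$ is therefore invariant. It contains the density difference of the exact solution.

\emph{Step 4: conclusion.} For $t\ge t_n$ the profile $G_n$ creates no field. By Step 3, the flows from time $\bar t$ to infinity converge, uniformly on a strip, to the flow of $f$. Lifting them by \eqref{lift}, we obtain solutions whose profiles at time $\bar t$ converge to $\mathbf f(\bar t)$ in $\cG^1$. Lemma \ref{Lfin} carries the convergence back to time zero.
\end{proof}

\section{Two cascades and the permanent field}
\subsection{Coordinates and parameters}
Let $G$ be the final state of $F^0$. Choose an integer $n_0$ larger than all its spatial frequencies. Let $A$ have the rows
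\[
\mathbf p=(1,n_0,0,\dots,0),\qquad (1,n_0+1,0,\dots,0),\qquad e_3,\dots,e_d .
\]
In the new variables, $G$ has no nonzero spatial mode on the first two coordinate axes, and $\kappa_0:=\fg_{12}/\fg_{22}>0$.

By Lemma \ref{Lfin} we may replace $G$ by $(G+\eps'\nu)/(1+\eps')$ with $\eps'$ small. Thus we assume $c\nu\le G\le C\nu$. Such two-sided bounds survive transport with bounded velocity displacement, and changes that are small in $\cG^s$. All the solutions below are therefore positive. Every perturbation that we add has zero mass.

Let $B\ge1$ bound the spectra of $G$ and $\vartheta$, and fix an integer $Q\ge5B$. Let $\beta_0$ be the $2$-periodic function equal to $\pi\sqrt{1-u^2}$ on $[-1,1]$. Its Fourier coefficients are $O(|n|^{-3/2})$, so they are summable. A coordinate of a uniformly distributed point on the unit sphere is uniform on $[-1,1]$. Hence the Bessel function $J_0$ satisfies
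\begin{equation}\label{bessel}
\frac12\int_{-1}^1J_0\big(j\beta_0(u)\big)du=\frac{\sin\pi j}{\pi j}=0\qquad(j\in\Z\setminus\{0\}).
\end{equation}
Let $\beta_0^{(n)}\in\cB$ be the $n$-th Fourier sum of $\beta_0$ multiplied by $\chi_0(u/n)$, where $\chi_0\in\cB$ and $\chi_0(0)=1$. Then $\beta_0^{(n)}\to\beta_0$ locally uniformly, and $\|\beta_0^{(n)}\|_A\le C_0$ for all $n$.

Fix an even $\beta_1\in\cB$ with $\beta_1(0)>0$ and $\|\beta_1\|_A\le b$. Finally, fix an integer $P\ge5B$ such that
\begin{equation}\label{Pchoice}
P^2\beta_1(0)\ge B^2+4,\qquad C_0Q/(\kappa_0P)\le b .
\end{equation}

\subsection{The first cascade}
\begin{lem}\label{L1}
Arbitrarily close in $\cG^s$ to the initial datum of the free solution with final state $G$, there is the initial datum of a free solution whose final state $G_1$ has the following properties.
\begin{enumerate}[(a)]
\item $c\nu\le G_1\le C\nu$, and $\wh{G_1}$ is supported in $\{|k_j|,|\xi_j|\le B\text{ for }j\ge2\}$.
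\item $G_1$ has no nonzero mode on the second axis. Its modes on the first axis are multiples of $P$.
\item The spatial average $f_*$ of $\Pi_1G_1$ is even, and $L(f_*)=-\vs$.
\end{enumerate}
\end{lem}
\begin{proof}
The marginal $\mu=\Pi_1^PG$ is homogeneous and even. Since $|\wh G|\le1$, it satisfies $\int|\zeta\wh\mu|\le B^2/P^2\le1/20$. Apply Proposition \ref{P} with $\fe=0$ and $\beta=\tau\beta_1$. At time $B+1$, replace $G$ by $G+\iota_1^Pg_T$, which is $(1,P)$-admissible. By Lemma \ref{Lfin}, the initial datum changes by $o(1)$ as $T\to\infty$.

Let $G'$ be the new final state. We have $L(\Pi_1G')=P^2L(\Pi_1^PG')$, and so
\[
L(\Pi_1G')=L(\Pi_1G)+\tfrac12\vs\tau P^2\beta_1(0)+o(1),\qquad |L(\Pi_1G)|\le B^2/2 .
\]
By \eqref{Pchoice} and continuity, some $\tau\in[-1,1]$ gives $L(\Pi_1G')=-\vs$.

Fix an even band-limited Schwartz function $e_*(v)$ with $\int e_*=0$ and $L(e_*)=1$. Put $G_n=\chi(D/n)G'+\tau_n\iota_1e_*$, and choose $\tau_n$ so that $L(\Pi_1G_n)=-\vs$. Since $G'$ is analytic, $\tau_n$ is exponentially small. Proposition \ref{Pcut} applies, and we take for $G_1$ a term of this sequence with large index.

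Properties (a) and (c) follow from the construction. Every mode of $G_1$ is a mode of $G$ plus a multiple of $Pe_1$. Since $P>B$, this gives (b).
\end{proof}

\subsection{The second cascade}
\begin{lem}\label{L2}
Arbitrarily close in $\cG^s$ to the initial datum of the free solution with final state $G_1$, there is the initial datum of a free solution whose final state $G_2$ satisfies $c\nu\le G_2\le C\nu$ and $\Pi_1G_2=f_*$.
\end{lem}
\begin{proof}
Let $B_1\ge B$ bound the spectrum of $G_1$.

\emph{Step 1: approximate removal.} The marginal $\Pi_2^QG_1$ is homogeneous. By Lemma \ref{L1}(a), it satisfies the hypothesis of Proposition \ref{P}, because $B^2/Q^2\le1/20$. Apply that proposition with $\fe=1$ and $\beta=Q\beta_0^{(n)}/(\kappa_0P)$. Below, $o(1)$ refers to $n\to\infty$, with $T=T(n)$ growing sufficiently fast. Let $\Psi$ be the total flow \eqref{lift}, and set
\[
R=\Pi_1\big[(G_1+\iota_2^Qg_T)\circ\Psi^{-1}\big]-f_* .
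\]
We claim that $|R|\le o(1)\nu_1(v_1)$.

The contribution of $g_T$ satisfies this bound. Since $Q>B$, only the modes of $G_1$ on the first axis contribute to $R$. Write them as $e^{ijPz_1}\mathsf G_j(v)$. By Proposition \ref{P}(iii), the flow changes the phase $y+Tu$ by $o(1)$. So $\Psi^{-1}$ moves $v$ by $o(1)$, and it moves $z_1$ by $\kappa_0Q^{-1}\beta(u)\sin(y+Tu)+o(1)$. Averaging in $z_2$ gives
\[
R=\sum_{j\ne0}e^{ijPz_1}\int\mathsf G_j(v)\,J_0\big(j\beta_0(Qv_2)\big)\,dv_2\cdots dv_d+o(1)\nu_1(v_1).
\]
By \eqref{bessel}, the Bessel factor has its frequencies in $\pi Q\Z\setminus\{0\}$. The $v_2$-frequencies of $\mathsf G_j$ are at most $B$. Every integral therefore vanishes, and the claim follows.

The flow conserves $(k_1,\xi_1)$ and the mass. Hence $\wh R$ is supported in $\{k\in P\Z,\ |k|,|\xi|\le B_1\}$, and $\wh R(0,0)=0$.

\emph{Step 2: exact removal.} For each of the finitely many $j$ with $|jP|\le B_1$, fix a real band-limited Schwartz function $\vartheta_j=\vartheta_{-j}$ with $\int\vartheta_jJ_0(j\beta_0)du=1$. Such a function exists because $J_0(j\beta_0)\not\equiv0$. Consider
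\[
h_*=\sum_je^{ijPz_1}H_j(v_1)\,Q\vartheta_j(Qv_2)\prod_{i\ge3}\vartheta(v_i).
\]
By \eqref{lift}, the Fourier transform of $\Pi_1(h_*\circ\Psi^{-1})$ at $(jP,\xi)$ equals $m_j(\xi)\wh H_j(\xi)$, where
\[
m_j(\xi)=\frac1{2\pi}\iint\vartheta_j(u)\,e^{-i\kappa_0(jP\Delta y+\xi\Delta u)/Q}\,dy\,du .
\]
By Proposition \ref{P}(iii), $m_j\to1$ in $C^\infty$ on bounded sets.

Define $\wh H_j=-\wh R(jP,\cdot)/m_j$. Then $h_*$ is real, its spectrum lies in a fixed compact set, and $|h_*|\le o(1)\nu$. So $h_*\to0$ in $\cG^s$. Moreover $\Pi_2^Qh_*=0$, because $\wh H_0(0)=0$. Adding $h_*$ therefore does not change the flow $\Psi$.

At time $B_1+1$, replace $G_1$ by the $(2,Q)$-admissible profile $G_1+\iota_2^Qg_T+h_*$. By Lemma \ref{Lfin}, the initial datum changes by $o(1)$. The new final state $G''$ satisfies $\Pi_1G''=f_*$ exactly.

\emph{Step 3: switching off.} Apply Proposition \ref{Pcut} to the truncations $\chi(D/n')G''$. Since $f_*$ is band-limited, their first marginal is still $f_*$ for large $n'$.
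\end{proof}

\subsection{The steady wave and the norm growth}
\begin{proof}[Proof of Theorem \ref{T}]
\emph{Step 1: BGK waves near $f_*$.} Let $f_\tau=f_*+\tau e_*$. This function is even and entire, and it is bounded by $C\nu_1(\operatorname{Re}v)$ on strips. Consequently
\[
n_\tau(\phi)=\int f_\tau\big(\sqrt{v^2+2\phi}\big)\,dv
\]
is analytic near $\phi=0$, with $n_\tau(0)=1$ and $n_\tau'(0)=-L(f_\tau)=\vs-\tau$.

Solve $\phi''=-\vs(n_\tau(\phi)-1)$ with $\phi(0)=\alpha$ and $\phi'(0)=0$. For small $(\alpha,\tau)$ the solution is periodic. Its period is continuous in $(\alpha,\tau)$ and tends to $2\pi/\sqrt{1-\vs\tau}$ as $\alpha\to0$. By the intermediate value theorem, there are $(\alpha_n,\tau_n)\to0$, with $\alpha_n>0$, for which the period is $2\pi$. Then
\[
B_n(x,v)=f_{\tau_n}\big(\sqrt{v^2+2\phi_n(x)}\big)
\]
is a steady one-dimensional solution of mean density one, with field $-\phi_n'\not\equiv0$.

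The functions $\phi_n$ tend to zero uniformly on a complex strip. One of the two values of $\sqrt{v^2+2\phi}$ lies within $\sqrt{2|\phi|}$ of $v$. Hence $B_n\to f_*$ in $\cG^1$.

\emph{Step 2: the permanent field.} Take the free solution of Lemma \ref{L2}, and a time $t_*$ larger than the radius of the spectrum of $G_2$. Add $\iota_1(B_n-f_*)$ to its distribution function at time $t_*$. The resulting profile is positive and $(1,1)$-admissible with band less than $t_*$. The first marginal of the new distribution function is $B_n$.

For $t\ge t_*$ the solution is therefore transported by the steady field $-\phi_n'(x_1)\mathbf w$, where $\mathbf w=\fg e_1/\fg_{11}$. In the original variables this field is $-\na_x[\phi(\mathbf p\cdot x)]$ with $\phi=\phi_n/|\mathbf p|^2$. By Lemma \ref{Lfin}, the solution extends back to time zero, and its initial datum changes by $o(1)$.

\emph{Step 3: exponential growth.} Since $\phi_n''(0)<0$, the point $(x_1,v_1)=(0,0)$ is a hyperbolic equilibrium of the steady flow. Take a point $(\bar x,\bar v)$ on its stable manifold with $\bar x\notin2\pi\Z$. Consider two trajectories, one with $(x_1,v_1)=(0,0)$ at time $t_*$, and the other displaced from it by $(\bar x\mathbf w,\bar v\mathbf w)$. Their difference in position and in velocity stays parallel to $\mathbf w$, and so it is $O(e^{-\omega t})$ for some $\omega>0$.

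The function $F$ is constant on each trajectory. If the two values differ, the second bound in \eqref{concl} follows.

If they agree, add at time $t_*$ a small multiple of $(1-\cos x_1)e^{-v_1^2}\wt\vartheta(v_2,\dots,v_d)$. Here $\wt\vartheta$ is a band-limited Schwartz function of integral zero that does not vanish at the starting point of the second trajectory. This addition preserves admissibility, positivity and the first marginal, and it separates the two values.

Each of the finitely many modifications changes the initial datum by an arbitrarily small amount. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $G\ge0$ have mean density one, an even spatial average, and a finite norm $\|G\|_{1/3,\lambda_1/2}$. Multiply $G$ by a wide even Gevrey-2 cutoff in $v$. Convolve the result with an even, nonnegative, band-limited approximate identity, and normalize the mass. This gives nonnegative band-limited Schwartz functions $G_n$ with even averages, which converge to $G$ in that norm.

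In case (a), take $G=\mu$. The $G_n$ are then steady free solutions.

In case (b), we use the following two results from \cite[Theorems 1.1 and 1.2]{IPWW}. A neutral perturbation that is small in $\|\cdot\|_{1/3,\lambda_1}$ has a final state $G$ with $\|G-\mu\|_{1/3,3\lambda_1/4}$ small. Conversely, every final state of the same mass that is close to $\mu$ in $\|\cdot\|_{1/3,\lambda_1/2}$ belongs to a unique small solution on $[0,\infty)$. The initial datum of that solution, measured in $\|\cdot\|_{1/3,3\lambda_1/8}$, is a Lipschitz function of the final state.

In \cite{IPWW} this solution is obtained as the limit of the solutions that equal the final state at large finite times. For $G_n$ it is therefore free, and by transport it is nonnegative and Schwartz. The corresponding initial data converge to $F^0(0)$.

In both cases it remains to apply Theorem \ref{T} to the $n$-th solution, with $n$ large.
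\end{proof}

\appendix
\section{Stability on bounded time intervals}
\begin{lem}\label{Lfin}
Let $0<s\le1/2$. Let $F$ be a smooth solution on a compact interval $I$, with $\nu^{-1}(|F|+|\na F|)$ bounded and $[F(t')]_{s,r}<\infty$ for some $t'\in I$ and $r>0$. If $F_n(t')\to F(t')$ in $\cG^s$, then for large $n$ the corresponding solutions exist on $I$, and $F_n(t)\to F(t)$ in $\cG^s$ for every $t\in I$. The same statement holds for profiles.
\end{lem}
\begin{proof}
Let $N_k(t)=\max_{|\alpha|=k}\|\nu^{-1}\pa^\alpha F\|_\infty$. The Poisson force kernel is integrable, so $\|\pa^\alpha E\|_\infty\le CN_{|\alpha|}$. Differentiate the equation and integrate along characteristics, using $|\na\nu|\le C\nu$. For $k\ge2$ we obtain, in integrated form,
\[
|N_k'|\le C(1+N_0+N_1)\,kN_k+C\sum_{j=2}^{k-1}\binom kjN_jN_{k-j+1}.
\]
Since $1/s\ge2$,
\[
\sum_{j=2}^{k-1}\binom kj\big((j-1)!\,(k-j)!\big)^{1/s}\le k\big((k-1)!\big)^{1/s}.
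\]
Induction on $k$ gives $N_k(t)\le C_1(C_2e^{C_3|t-t'|})^{k-1}((k-1)!)^{1/s}$. The constants depend only on the initial Gevrey bound and on $\sup_I(N_0+N_1)$.

Let $D=\max_{|\alpha|\le1}\|\nu^{-1}\pa^\alpha(F_n-F)\|_\infty$. The equation for the difference gives $|D'|\le C(1+N_0+N_1+N_2+D)D$. Hence $F_n$ exists on $I$ for large $n$, and $D\to0$ uniformly. The first paragraph then bounds $F_n$ uniformly in a Gevrey norm. Interpolation gives convergence of each derivative, and thus convergence in $\cG^s$ with a smaller radius. The passage to profiles is a linear change of variables that is bounded on $I$.
\end{proof}

\end{document}
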